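\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\En}{\mathbb{E}_n}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\renewcommand{\hat}{\widehat}

\begin{document}

\title[Immunized Moments Are Necessary]{Immunized Moments Are Necessary: Efficiency Bounds for Inference After a Slow First Step}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inference after model selection or machine learning relies on moment equations that are immunized (Neyman orthogonal) against first-step error. We prove the converse. In any smooth conditional likelihood model where the first-step error is known only to be at most $\eps_n$, root-$n$ inference requires a moment immunized to every order $j$ with $\sqrt n\eps_n^j\to\infty$. The smallest variance of such a moment is the exact asymptotic minimax bound. This extends efficiency theory past the $n^{-1/4}$ barrier. Exact sparsity does not remove the obstruction: the growth condition $s\log p\lesssim\sqrt n$ can be relaxed only if a second-order immunized moment exists. In the partially linear model with an independent treatment error, we find the efficient variance at every polynomial first-step rate and approach it without knowing the error law.
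\end{abstract}

\maketitle

\section{Intuition for the Necessity of Immunization}

The argument is easiest to see in the partially linear model
\begin{equation}\label{plm}
y_i=\alpha_0d_i+g(z_i)+\zeta_i,\qquad d_i=m(z_i)+v_i .
\end{equation}
For now let $z_i,\zeta_i,v_i$ be independent, with $\zeta_i\sim N(0,1)$ and with $v_i$ having a known smooth density $f$. An auxiliary sample has produced estimates of $g$ and $m$, whose errors $u_g$ and $u_m$ have size $\eps_n$.

Belloni, Chernozhukov and Hansen (2013, 2014), hereafter BCH, obtain root-$n$ inference when $\eps_n=o(n^{-1/4})$. If $s$ out of $p$ controls matter, then $\eps_n^2=s\log p/n$ and the requirement is $s\log p=o(\sqrt n)$. Their device is a moment equation with zero derivative in the nuisance parameter. They call this immunization, trace it to Neyman (1979), and describe it as critical in nonlinear models too. They also use sample splitting to push $s$ toward $n/\log p$.\footnote{Their split-sample theorem assumes that the selected controls leave an approximation error of order $o(n^{-1/4})$, so it does not conflict with the lower bounds below.} Two questions follow. Is immunization the only route to root-$n$ inference? What is the best attainable precision when the first step is slower than $n^{-1/4}$?

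If only the size of $(u_g,u_m)$ is known, these functions may oscillate so quickly that their sample values look like independent draws. They then act as an unobserved control. Averaging over a control with $\Cov(u_g,u_m)=\kappa$ adds the term $\kappa\zeta H_1(v)$ to the likelihood ratio, where $H_1=-f'/f$. The part of the score for $\alpha_0$ that survives ordinary partialling out is $\zeta v$.

The covariance $\kappa$ is known only up to $\eps_n^2$. If $\sqrt n\eps_n^2\to0$, it can be ignored, and the information about $\alpha_0$ is $\Var(v)$. If $\sqrt n\eps_n^2\to\infty$, it is a free nuisance parameter, and the information falls to
$$
\min_\kappa\E\{v-\kappa H_1(v)\}^2=\Var(v)-1/\mathcal I(f),\qquad \mathcal I(f)=\E H_1(v)^2 .
$$
This is zero when $v$ is normal and positive otherwise. Once $\sqrt n\eps_n^3\to\infty$, the third moments of the unobserved control become nuisance parameters as well, and the information can fall again.

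We show that this reasoning is exact and general. Theorem \ref{t:equiv} identifies first-step error with an unobserved control at every sample size. Theorem \ref{t:dual} deduces, without smoothness, that no estimator of an average beats the best sample moment by more than a factor $2\sqrt2$. Theorem \ref{t:main}, the main result, gives the efficiency bound in every smooth model at every polynomial first-step rate. Theorem \ref{t:sparse} carries the bound over to exactly sparse models, and Theorem \ref{t:plm} constructs nearly efficient estimators for (\ref{plm}) with $f$ unknown.

The sufficiency of immunization is well understood. See Chernozhukov et al.\ (2018) for the first order, and Waterman and Lindsay (1996), Mackey, Syrgkanis and Zadik (2018), and Bonhomme, Jochmans and Weidner (2024) for higher orders. The formulation in which only the rate is known is due to Balakrishnan, Kennedy and Wasserman (2023), who obtain lower bounds for several functionals. Jin and Syrgkanis (2024, 2025) treat average treatment effects and linear functionals of generalized regressions. For (\ref{plm}), Jin, Mackey and Syrgkanis (2025) prove that the first-order rate is optimal with normal $v$ and can be improved with non-normal $v$. Under sparsity, Cai and Guo (2017), Javanmard and Montanari (2018), and Bradic et al.\ (2025) give lower bounds for regression coefficients. These lower bounds give rates for particular classes of parameters. To our knowledge, the converse for general models and all orders is new, as are the efficiency bounds beyond $n^{-1/4}$.\footnote{Our optimality statements are minimax. A minimax estimator can be inadmissible in this setting; see Liu, Mukherjee and Robins (2026).}

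\section{Necessary and Sufficient Conditions in General Models}

\subsection{First-Step Error as an Unobserved Control}
We observe i.i.d.\ pairs $(z_i,w_i)_{i=1}^n$, where $z_i$ contains the controls and $w_i$ the remaining variables. The first step is held fixed, and $u(z)$ denotes its error. We write $\En$ for the sample average. All functions are measurable.

\medskip
\noindent\textbf{Condition SA (Structure-Agnostic Model).} \textit{(i) The law $\mu$ of $z$ belongs to a convex set of laws dominated by a non-atomic probability $\mu_0$ on a standard Borel space. (ii) Given $z$, the variable $w$ has density $\mathsf p(w\mid z,u(z))$ with respect to a $\sigma$-finite measure $\nu$. The function $u$ takes values in a measurable space $\mathcal U$. (iii) All that is known about $u$ is that $\E_\mu\varrho_l(z,u(z))<1$ for finitely many given functions $\varrho_l\ge0$. (iv) The target is $\alpha=\E_\mu\tau(z,u(z))$, with $\tau$ bounded.}
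\medskip

Let $\mathbf P$ be this class, assumed non-empty. Bounds in $L^q$ are of the form (iii), and uniform bounds are imposed through $\mathcal U$. The space $\mathcal U$ may be infinite-dimensional, so $u(z)$ can describe the whole conditional law of $w$.

Let $\mathbf Q\supset\mathbf P$ be the class with an \emph{unobserved control}. A member of $\mathbf Q$ consists of $\mu$, finitely many functions $u_j$, and probabilities $\pi_j(z)$. Each observation independently draws an unobserved label $j$ from $\pi(z)$ and uses $u_j(z)$. The expectations in (iii) and (iv) now include the label. Concatenating lists of functions shows that the set of pairs (law of $(z,w)$, value of $\alpha$) generated by $\mathbf Q$ is convex.

\begin{theorem}[\textbf{Equivalence with an Unobserved Control}]\label{t:equiv}
Under Condition SA, for every $n$, every estimator $\hat\alpha$ and every lower semicontinuous loss $\ell\ge0$,
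$$\sup_{\mathbf P}\E\,\ell(\hat\alpha-\alpha)=\sup_{\mathbf Q}\E\,\ell(\hat\alpha-\alpha).$$
\end{theorem}

For two members of $\mathbf Q$ with densities $\mathsf q,\mathsf q'$ and targets $\alpha,\alpha'$, put $D=\int(\mathsf q-\mathsf q')^2/(\mathsf q+\mathsf q')$. Let $\omega_n$ be the supremum of $\alpha-\alpha'$ over pairs with $D\le1/n$.

\begin{theorem}[\textbf{Sample Moments Are Minimax}]\label{t:dual}
Under Condition SA, for every $n$, every estimator has $\sup_{\mathbf P}\{\E(\hat\alpha-\alpha)^2\}^{1/2}\ge\omega_n/4$. There is a bounded function $\phi(z,w)$ such that
$$\sup_{\mathbf P}\big\{|\E\phi-\alpha|+\sqrt{\Var(\phi)/n}\big\}\le\omega_n/\sqrt2 .$$
Hence $\En\phi$ is minimax for root mean squared error up to the factor $2\sqrt2$.
\end{theorem}

The random partition behind Theorem \ref{t:equiv} goes back to Ritov and Bickel (1990) and Robins and Ritov (1997). Given that theorem, Theorem \ref{t:dual} follows from the convex duality of Donoho and Liu (1991), Juditsky and Nemirovski (2009), and Polyanskiy and Wu (2019).

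\subsection{The Efficiency Bound}
We now allow a finite-dimensional parameter $\theta=\theta^\circ+t$ that is common to all observations. The nuisance function is $\eta(z)=\eta^\circ(z)+u(z)$, where $\eta^\circ$ is the first step and $u(z)\in\mathcal U=[-R,R]^k$. The target is
$$\alpha=\E_\mu\tau(z,t,u(z)).$$
This covers both components of $\theta$ and average effects. Let $\mathrm P_0$ be the law with $\mu=\mu_0$, $t=0$ and $u=0$, where $\mu_0$ is as in Condition SA. Let $\E_0$ be its expectation and $\alpha^\circ$ its target. Let $L(t,u)=L(z,w;t,u)$ be the density of $w$ given $z$, relative to its conditional law under $\mathrm P_0$.

\medskip
\noindent\textbf{Condition SM (Smoothness).} \textit{For $t$ in a fixed ball around zero and $u\in\mathcal U$, the map $(t,u)\mapsto L(t,u)$ is infinitely differentiable into $L^4(\mathrm P_0(\cdot\mid z))$, and $\tau(z,t,u)$ is infinitely differentiable in $(t,u)$. These maps, each of their derivatives, and $\E_0[L(t,u)^{-4}\mid z]$ are bounded uniformly in $(z,t,u)$.}

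\medskip
\noindent\textbf{Condition FS (First Step).} \textit{Fix $q\in[2,\infty]$ and $a>0$, and put $\delta_n=\log n/\sqrt n$. The class $\mathbf P_n$ consists of all $(\mu,t,u)$ with
$$|d\mu/d\mu_0-1|\le\delta_n,\qquad |t|\le\delta_n,\qquad \|u_l\|_{L^q(\mu)}<\eps_{nl}\quad(l=1,\dots,k),$$
where $0<\eps_{nl}\le n^{-a}$. If $q<\infty$, the $\eps_{nl}$ have a common value $\eps_n$. The sequences $\sqrt n\eps_n^\gamma:=\sqrt n\prod_l\eps_{nl}^{\gamma_l}$ for multi-indices $\gamma$, and $\sqrt n\eps_n^q$ if $q<\infty$, have limits in $[0,\infty]$.}
\medskip

The last requirement always holds along a subsequence. We call the rates \emph{interior} if all these limits are $0$ or $\infty$. We call the first step \emph{coarse} if $q<\infty$ and $\sqrt n\eps_n^q\to\infty$. Define the finite set
$$\Gamma=\{\gamma\ne0:\ \sqrt n\eps_n^\gamma\to\infty\}.$$
The conditional bias of a moment $\phi\in L^2(\mathrm P_0)$ is
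$$b_\phi(z,t,u)=\E_0[\phi L(t,u)\mid z]-\tau(z,t,u).$$
We say that $\phi$ is \emph{immunized} if, for almost every $z$,
\begin{equation}\label{imm}
b_\phi(z,0,0)=0,\qquad \E_0\,\partial_tb_\phi(z,0,0)=0,\qquad \partial_u^\gamma b_\phi(z,0,0)=0\quad(\gamma\in\Gamma).
\end{equation}
For a coarse first step we also require $b_\phi(z,0,u)=0$ for all $u\in\mathcal U$. We say that $\phi$ is \emph{regular} if $\E_0[\phi^4\mid z]$ is bounded. Set
$$V=\inf\{\Var_0(\phi):\ \phi\text{ is immunized}\},\qquad\inf\emptyset=\infty .$$
A loss is \emph{bowl-shaped} if it is a non-negative, non-decreasing, lower semicontinuous function of the absolute error. Below, $Z\sim N(0,1)$.

\begin{theorem}[\textbf{Efficiency Bound After a Slow First Step}]\label{t:main}
Suppose that Conditions SM and FS hold.

(1) For every bowl-shaped loss $\ell$,
\begin{equation}\label{bound}
\liminf_{n\to\infty}\ \inf_{\hat\alpha}\ \sup_{\mathbf P_n}\ \E\,\ell\big(\sqrt n(\hat\alpha-\alpha)\big)\ \ge\ \E\,\ell(\sqrt V Z).
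\end{equation}
The right side means $\sup\ell$ when $V=\infty$. In particular, if no immunized moment exists, then no estimator is uniformly root-$n$ consistent.

(2) If $\phi$ is immunized and regular, then $\check\alpha=\En\phi$ is root-$n$ consistent uniformly over $\mathbf P_n$. If the rates are interior, then along every sequence in $\mathbf P_n$,
$$\sqrt n(\check\alpha-\alpha)\rightsquigarrow N(0,\Var_0(\phi)),\qquad \En(\phi-\check\alpha)^2\to_P\Var_0(\phi).$$
For interior rates the bound is therefore attained whenever the variance-minimizing moment is regular.
\end{theorem}

The localization of $(t,\mu)$ is the usual one in efficiency theory. It strengthens claim (1), and in claim (2) it amounts to having a preliminary estimate of $\theta$.

When the first step is not coarse, $V$ is explicit. Evaluate all functions at $(t,u)=(0,0)$, and let
$$S_\Gamma=(\partial_u^\gamma L)_{\gamma\in\Gamma},\qquad\dot\tau=(\partial_u^\gamma\tau)_{\gamma\in\Gamma},\qquad G(z)=\E_0[S_\Gamma S_\Gamma'\mid z].$$
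Suppose that the generalized inverse $G(z)^+$ is bounded. Put
$$A(z)=G^+\E_0[S_\Gamma\,\partial_tL'\mid z],\quad \tilde S=\partial_tL-A'S_\Gamma,\quad I=\E_0\tilde S\tilde S',\quad \iota=\E_0[\partial_t\tau-A'\dot\tau].$$
Then (\ref{imm}) is solvable if and only if $\dot\tau\in\operatorname{range}G$ almost surely and $\iota\in\operatorname{range}I$. In that case the solution of least variance is regular, and it is given by
\begin{equation}\label{formula}
\phi^*=\tau+\dot\tau'G^+S_\Gamma+\iota'I^+\tilde S,\qquad V=\Var_0(\tau)+\E_0[\dot\tau'G^+\dot\tau]+\iota'I^+\iota .
\end{equation}
So in this setting, \emph{root-$n$ estimation is possible if and only if an immunized moment exists}.

Write $V_r$ for the bound with $\Gamma=\{1\le|\gamma|\le r\}$. Then $V_1$ is the classical semiparametric bound, and $V_1\le V_2\le\cdots$. For a common rate with $q=\infty$, the bound is $V_r$ on the range $n^{-1/(2r)}\ll\eps_n\ll n^{-1/(2r+2)}$. If only mean-square rates are known ($q=2$), there is a single threshold: once $\eps_n\gg n^{-1/4}$, a moment must be unbiased at \emph{every} value of the nuisance function.

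\subsection{Proof of Theorems \ref{t:equiv} and \ref{t:dual}}\mbox{}

Step 1. (Theorem \ref{t:equiv}.) By monotone approximation, we may take $\ell$ bounded and Lipschitz. Fix a member of $\mathbf Q$. Split the space of $z$ into $N$ cells of $\mu$-mass $1/N$, and attach an independent uniform variable $\xi_j$ to cell $j$. At each point $z$, select a label by applying the quantile function of $\pi(z)$ to the variable of the cell containing $z$. This defines a random function $u^\xi$.

For bounded $F$, the integral $\int F(z,u^\xi(z))\,d\mu$ is a sum of $N$ independent terms. Its mean is $\E_\mu\sum_j\pi_j(z)F(z,u_j(z))$ and its variance is at most $\|F\|_\infty^2/N$. By truncation, it converges in probability to its mean for integrable $F$ too. Hence, as $N\to\infty$, the function $u^\xi$ satisfies the strict inequalities in (iii) with probability tending to one, and its target converges to $\alpha$.

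Draw $\xi$, and then a sample from $(\mu,u^\xi)$. When $z_1,\dots,z_n$ lie in distinct cells, their labels are conditionally independent. The law of this sample is therefore within total variation $n^2/N$ of that of a sample from the given member of $\mathbf Q$. Letting $N\to\infty$ shows that the risk of this member is at most the supremum over $\mathbf P$.

Step 2. (Lower bound in Theorem \ref{t:dual}.) If $D\le1/n$, then $\int\sqrt{\mathsf q\mathsf q'}\ge1-D/2$. The affinity of the two $n$-fold products is thus at least $(1-1/(2n))^n\ge1/2$. Integrate $|\alpha-\alpha'|\le|\hat\alpha-\alpha|+|\hat\alpha-\alpha'|$ against the geometric mean of the product densities, and apply Cauchy--Schwarz. The two root mean squared errors add up to at least $|\alpha-\alpha'|/2$. Now apply Theorem \ref{t:equiv}.

Step 3. (Upper bound.) For a pair $Q,Q'$ in $\mathbf Q$, let
$$F(\phi;Q,Q')=(\alpha-\E_Q\phi)-(\alpha'-\E_{Q'}\phi)+\frac{\sqrt{\Var_Q\phi}+\sqrt{\Var_{Q'}\phi}}{\sqrt n}.$$
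Restrict $\phi$ to the ball of radius $2n\|\tau\|_\infty$ in $L^\infty(\mu_0\otimes\nu)$, which is weak-star compact. The function $F$ is convex and weak-star lower semicontinuous in $\phi$, and concave in the pair. By the minimax theorem of Fan (1953), $\min_\phi\sup_{Q,Q'}F=\sup_{Q,Q'}\min_\phi F$.

Fix a pair and put $\Delta=\alpha-\alpha'$. If $\Delta\le0$ or $D\le1/n$, then $\phi=0$ gives $F\le\omega_n$. Otherwise take
$$\phi=\frac{\Delta}{D}\cdot\frac{\mathsf q-\mathsf q'}{\mathsf q+\mathsf q'},$$
which lies in the ball. Then $\E_Q\phi-\E_{Q'}\phi=\Delta$ and $\E_Q\phi^2+\E_{Q'}\phi^2=\Delta^2/D$, so $F\le\sqrt2\,\Delta/\sqrt{nD}$. Shrinking the pair toward its midpoint by the factor $(nD)^{-1/2}$ gives a pair with discrepancy $1/n$. Hence $\Delta/\sqrt{nD}\le\omega_n$.

It follows that some $\phi$ has $\sup_{Q,Q'}F\le\sqrt2\,\omega_n$. This supremum is the sum of a supremum over $Q$ and a supremum over $Q'$. Adding a constant to $\phi$ makes the two equal, which proves the claim. \qed

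\subsection{Proof of Theorem \ref{t:main}}
We use the following lemma, which is proved in Section \ref{s:def}.

\begin{lemma}[Local Minimax Bound]\label{lam}
For each $\lambda\in\R$ and all large $n$, let $Q_{n,\lambda}$ have density $\bar L_{n,\lambda}$ with respect to $\mathrm P_0$ and target $\alpha_{n,\lambda}$. Suppose that $1/\bar L_{n,0}$ is bounded in $L^4(\mathrm P_0)$ and that
\begin{equation}\label{expand}
\bar L_{n,0}\to1,\qquad\sqrt n(\bar L_{n,\lambda}-\bar L_{n,0})\to\lambda S,\qquad\sqrt n(\alpha_{n,\lambda}-\alpha_{n,0})\to\lambda\dot\alpha,
\end{equation}
where the first two limits are in $L^4(\mathrm P_0)$ and $S\neq0$. Then, for every bounded Lipschitz bowl-shaped loss,
$$\sup_{\mathcal F\subset\R\ \mathrm{finite}}\ \liminf_n\ \inf_{\hat\alpha}\ \max_{\lambda\in\mathcal F}\ \E_{Q_{n,\lambda}}\ell\big(\sqrt n(\hat\alpha-\alpha_{n,\lambda})\big)\ge\E\,\ell(Z\dot\alpha/\|S\|_2).$$
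\end{lemma}

Step 1. (Dual form of $V$.) Consider the operators $D_jF=\partial_u^\gamma F(0)$ with $\gamma\in\Gamma$. For a coarse first step, use instead the operators $D_jF=F(v_j)-F(0)$ with $v_j\in\mathcal U$. A \emph{direction} $h$ consists of a bounded function $c_0(z)$ with $\E_0c_0=0$, a vector $t$, and bounded functions $c_j(z)$ attached to finitely many of these operators. Put
\begin{align*}
S(h)&=c_0+t'\partial_tL(0,0)+\textstyle\sum_jc_jD_jL(0,\cdot),\\
\dot\alpha(h)&=\E_0\big[c_0\tau(z,0,0)+t'\partial_t\tau(z,0,0)+\textstyle\sum_jc_jD_j\tau(z,0,\cdot)\big].
\end{align*}
Then
$$\E_0[\phi S(h)]-\dot\alpha(h)=\E_0\big[c_0b_\phi(z,0,0)+t'\partial_tb_\phi(z,0,0)+\textstyle\sum_jc_jD_jb_\phi(z,0,\cdot)\big].$$
So $\phi$ is immunized if and only if $\E_0\phi=\alpha^\circ$ and $\E_0[\phi S(h)]=\dot\alpha(h)$ for all $h$. In the coarse case this uses the continuity of $b_\phi$ in $u$. Every $S(h)$ has mean zero, so the Riesz representation theorem gives
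\begin{equation}\label{dualV}
V=\sup_{h:\,S(h)\ne0}\dot\alpha(h)^2/\|S(h)\|_2^2 .
\end{equation}
Directions with $S(h)=0$ and $\dot\alpha(h)\ne0$ are accounted for: adding a small non-zero $c_0$ to one of them makes the ratio arbitrarily large.

This also verifies (\ref{formula}). Write the vector of the $c_j$ as $c^*-At$. Then
$$S(h)=c_0+t'\tilde S+c^{*\prime}S_\Gamma,\qquad\dot\alpha(h)=\E_0[c_0\tau]+t'\iota+\E_0[c^{*\prime}\dot\tau],$$
and the three terms of $S(h)$ are orthogonal. If a range condition fails, projecting $\dot\tau$ or $\iota$ on the corresponding null space gives a direction with $S(h)=0<\dot\alpha(h)$. Otherwise the direction $c_0=\tau-\alpha^\circ$, $c^*=G^+\dot\tau$, $t=I^+\iota$ attains (\ref{dualV}), and $S(h)=\phi^*-\alpha^\circ$.

Step 2. (Least favorable unobserved control.) Fix $h$ with $S(h)\ne0$. We construct a probability $\pi^0$ and signed measures $\varsigma_j$ of total mass zero on a finite subset of $\mathcal U$.

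Suppose first that the first step is not coarse, and let $K=\max(1,\max_\Gamma|\gamma|)$. Let $\pi^0$ be uniform on the grid
$$\textstyle\prod_l\{0,\ \eps_{nl}/(2K),\ \dots,\ \eps_{nl}/2\}.$$
For $D_j=\partial_u^\gamma$, let $\varsigma_j$ be the product of forward difference quotients of orders $\gamma_l$ on this grid. Then $\int F\,d\varsigma_j$ is an average of $\partial_u^\gamma F$ over a box that shrinks to zero. The total variation of $\varsigma_j$ is $O(1/\eps_n^\gamma)=o(\sqrt n)$, because $\gamma\in\Gamma$.

Suppose next that the first step is coarse and that $h$ involves the points $v_1,\dots,v_J$. Let $\pi^0$ put mass $(\eps_n/R)^q/(2J)$ on each $v_j$ and the remaining mass on zero. Let $\varsigma_j$ be the unit mass at $v_j$ minus the unit mass at zero.

In both cases $\pi^0$ converges weakly to the unit mass at zero, and $|\varsigma_j|/\sqrt n\le o(1)\pi^0$. Hence, for fixed $\lambda$ and large $n$,
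$$\pi^\lambda(z)=\pi^0+\frac{\lambda}{\sqrt n}\sum_jc_j(z)\varsigma_j$$
is a probability. Let $Q_{n,\lambda}$ have $d\mu=(1+\lambda c_0/\sqrt n)\,d\mu_0$, common parameter $\lambda t/\sqrt n$, and an unobserved error drawn from $\pi^\lambda(z)$. For large $n$ it satisfies the restrictions of Condition FS, with the $L^q$ norms taken over the unobserved error too.

Step 3. (Proof of claim (1).) The density of $Q_{n,\lambda}$ is
$$\bar L_{n,\lambda}=(1+\lambda c_0/\sqrt n)\int L(\lambda t/\sqrt n,u)\,d\pi^\lambda(u).$$
By Condition SM and Step 2, the following limits hold in $L^4(\mathrm P_0)$:
\begin{gather*}
\int L(0,u)\,d\pi^0\to1,\qquad\int L(\lambda t/\sqrt n,u)\,d\varsigma_j\to D_jL(0,\cdot),\\
\sqrt n\int\{L(\lambda t/\sqrt n,u)-L(0,u)\}\,d\pi^0\to\lambda t'\partial_tL(0,0).
\end{gather*}
The analogous limits hold for $\tau$. This gives (\ref{expand}) with $S=S(h)$ and $\dot\alpha=\dot\alpha(h)$. By Jensen's inequality, $1/\bar L_{n,0}$ is bounded in $L^4(\mathrm P_0)$.

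Theorem \ref{t:equiv}, applied with the common parameter held fixed, shows that the risk of any estimator under $Q_{n,\lambda}$ is at most its supremum over $\mathbf P_n$. Lemma \ref{lam} and (\ref{dualV}) now give (\ref{bound}) for bounded Lipschitz losses. Monotone approximation gives the general case.

Step 4. (Proof of claim (2).) The bias of $\check\alpha$ is $\E_\mu b_\phi(z,t,u(z))$. Since $\phi$ is regular, the derivatives of $b_\phi$ are uniformly bounded. By the second condition in (\ref{imm}),
$$\big|\E_\mu[b_\phi(z,t,u(z))-b_\phi(z,0,u(z))]\big|\lesssim\delta_n(\delta_n+\E_\mu|u(z)|)=o(n^{-1/2}).$$
For a coarse first step, $b_\phi(z,0,u)=0$. Otherwise, Taylor's formula and (\ref{imm}) give
$$|b_\phi(z,0,u)|\lesssim\sum_{\gamma\notin\Gamma,\ 1\le|\gamma|\le K+1}|u^\gamma| .$$
If $q=\infty$, each term is at most $\eps_n^\gamma$. If $q<\infty$, its mean is $O(\eps_n^{\min(|\gamma|,q)})$, since $u$ is bounded. The bias is therefore $O(n^{-1/2})$, and it is $o(n^{-1/2})$ for interior rates.

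Uniformly over $\mathbf P_n$, we have $|\E\phi^j-\E_0\phi^j|\lesssim\delta_n+\E_\mu|u(z)|\to0$ for $j=1,2$. H\"older's inequality shows that $\E|\phi|^3$ is bounded. The claim follows from Chebyshev's inequality, Lyapunov's central limit theorem and the law of large numbers. \qed

\section{Exactly Sparse Models}

The errors constructed above are irregular, and one might hope that sparsity rules them out. It does not. Let $x$ be a dictionary of $p$ controls, which may depend on variables that are independent of $z$ and ignored by the first step. Let $\Lambda:\R\to[-R,R]$ be a smooth link with bounded derivatives and $|\Lambda(x)|\le|x|$, equal to the identity near zero. Put $\eps_n^2=s\log p/n$.

Let $\mathbf S_n(x)$ be the class in which $(t,\mu)$ is as in Condition FS and
$$u_l=\Lambda(x'\beta_l),\qquad\|\beta_l\|_0\le s,\qquad\|\beta_l\|_2\le\eps_n\qquad(l=1,\dots,k).$$
In this class the statistician is given a first step with the Lasso rate and also knows that its error is sparse.

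\begin{theorem}[\textbf{Inference Beyond Square-Root Sparsity}]\label{t:sparse}
Suppose that Condition SM holds. Let $s\to\infty$ and $s\log p/\sqrt n\to\infty$, with $\eps_n\le n^{-a}$ and $p\ge s^{2+a}$ for some $a>0$.

(1) Suppose that $G(z)^+$ is bounded for $\Gamma=\{1\le|\gamma|\le2\}$. There are orthonormal, uniformly bounded and uniformly sub-Gaussian dictionaries $x$ for which (\ref{bound}) holds over $\mathbf S_n(x)$ with $V=V_2$. If $V_2<\infty$ and $s\log p=o(n^{2/3})$, this bound is attained for every uniformly sub-Gaussian dictionary.

(2) Let $\mathbf P_n$ and $V$ be as in Theorem \ref{t:main}, with the common rate $\eps_n$. Fix a bounded Lipschitz bowl-shaped loss and $\delta>0$. There are dictionaries of at most $p$ controls for which (\ref{bound}) holds, up to $\delta$, over those members of $\mathbf P_n$ that satisfy $u_l=x'\beta_l$ with $\|\beta_l\|_0\le s$.
\end{theorem}

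The dictionaries in claim (1) have population Gram matrix equal to the identity. Their empirical sparse eigenvalues are well behaved by Rudelson and Zhou (2013), so the obstruction is not collinearity. Claim (1) says that, uniformly over such dictionaries, the square-root barrier can be crossed exactly when a second-order immunized moment exists.

Claim (2) says that for unrestricted dictionaries, sparsity adds nothing to the rate, at any order. For sub-Gaussian dictionaries with $s\log p\gg n^{2/3}$ we do not determine the exact bound. It is at least $V_2$, and Theorem \ref{t:main}(2) gives an upper bound.

\begin{proof}
As before, it is enough to consider bounded Lipschitz losses.

Step 1. (Dictionary for claim (1).) By Step 1 of the previous proof, there is a direction $h$ that attains $V_2$ in (\ref{dualV}) when $0<V_2<\infty$. When $V_2=\infty$, the ratio can be made arbitrarily large by changing $c_0$ alone. Write
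$$\textstyle\sum_jc_jD_j=c(z)'\nabla+\operatorname{tr}\{C(z)\nabla^2\},$$
with $C$ symmetric. Let $e_1,\dots,e_J$ be an orthonormal basis, in $L^2(\mu_0)$, of the span of the constant function and the entries of $c$ and $C$. These functions are bounded.

Put $M=\lfloor(s/J-1)/k\rfloor$ and $B=\lfloor p/s\rfloor$. For $i\le M$ and $b\le B$, let $\xi_{ib}$ be independent and uniform on $\{-1,1\}^k$. The dictionary consists of the functions $e_j(z)$ and $e_j(z)\xi_{ibl}$, padded with further independent signs to size $p$. It is orthonormal and bounded. Conditioning on $z$ shows that it is sub-Gaussian.

Let $\sigma=\kappa\eps_n$, where $\kappa>0$ is a small constant. For $\mathbf b\in\{1,\dots,B\}^M$, put
$$\bar\xi=M^{-1/2}\sum_{i\le M}\xi_{ib_i},\qquad U_{\mathbf b,\lambda}=\sigma\bar\xi+\frac{\lambda}{\sqrt n}\Big\{c(z)+\frac{C(z)\bar\xi}{\sigma}\Big\}.$$
Each coordinate of $U_{\mathbf b,\lambda}$ uses at most $J(1+kM)\le s$ controls. Its coefficient vector has norm $\sigma(1+o(1))$, because $\sqrt n\sigma^2\to\infty$. Let $P_{\mathbf b}$ be the model with $u=\Lambda(U_{\mathbf b,\lambda})$ and with $(t,\mu)$ as in Step 2 of the previous proof. For large $n$ it belongs to $\mathbf S_n(x)$, and its target does not depend on $\mathbf b$.

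Step 2. (Expansion.) Let $L_{\mathbf b}$ be the conditional density of $w$ under $P_{\mathbf b}$, and let $\bar L=\E_\xi L_{\mathbf b}$. Let $Q_{n,\lambda}$ have the same law of the controls as $P_{\mathbf b}$ and conditional density $\bar L$.

The vector $\bar\xi$ has mean zero, identity covariance and bounded moments. So, for $F$ with three bounded derivatives,
\begin{align*}
\sqrt n\,\E_\xi[F(U_{\mathbf b,\lambda})-F(U_{\mathbf b,0})]&=\lambda\,\E_\xi[(c+C\bar\xi/\sigma)'\nabla F(\sigma\bar\xi)]+O\big(1/(\sqrt n\sigma^2)\big)\\
&=\lambda\big[c'\nabla F(0)+\operatorname{tr}\{C\nabla^2F(0)\}\big]+o(1).
\end{align*}
Apply this to $L$ and $\tau$, composed with $\Lambda$, and treat $(t,\mu)$ as before. This gives (\ref{expand}) with $S(h)$ and $\dot\alpha(h)$, so Lemma \ref{lam} applies to $Q_{n,\lambda}$.

Step 3. (The support cannot be detected.) Suppose that $\mathbf b$ and $\mathbf b'$ agree in $N$ positions. For fixed $(z,w)$, the density $L_{\mathbf b}$ is a symmetric function of $M$ i.i.d.\ variables, and it shares $N$ of them with $L_{\mathbf b'}$. The Hoeffding decomposition and the inequality $\binom Nj/\binom Mj\le N/M$ give
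$$\Cov_\xi(L_{\mathbf b},L_{\mathbf b'})\le(N/M)\Var_\xi(L_{\mathbf b}).$$
By Condition SM and Cauchy--Schwarz, $\E_0[\Var_\xi(L_{\mathbf b})/\bar L\mid z]\le C_1\sigma^2$ for large $n$, where $C_1$ does not depend on $\kappa$ or $\lambda$. Writing $Q=Q_{n,\lambda}$, we obtain
\begin{equation}\label{overlap}
\E_Q\Big[\frac{dP_{\mathbf b}}{dQ}\frac{dP_{\mathbf b'}}{dQ}\Big]\le1+C_1\sigma^2N/M .
\end{equation}
For independent uniform $\mathbf b$ and $\mathbf b'$, the count $N$ is binomial with parameters $M$ and $1/B$. Hence
$$1+\chi^2\Big(B^{-M}\sum_{\mathbf b}P_{\mathbf b}^{\otimes n},\ Q^{\otimes n}\Big)\le\E\, e^{C_1n\sigma^2N/M}\le\exp\Big(\frac MB\,e^{C_1n\sigma^2/M}\Big).$$
Here $M/B\lesssim s^2/p\le p^{-a/(2+a)}$ and $n\sigma^2/M\lesssim\kappa^2\log p$. For small $\kappa$, the right side tends to one. The maximal risk over the $P_{\mathbf b}$ is therefore at least the risk under $Q_{n,\lambda}$, up to $o(1)$. This proves the lower bound in claim (1).

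For a sub-Gaussian dictionary we have $\|u_l\|_3\lesssim\eps_n$. Attainment follows from Theorem \ref{t:main}(2) with $q=3$, applied to the moment (\ref{formula}).

Step 4. (Claim (2).) Take the laws $Q_{n,\lambda}$ from the proof of Theorem \ref{t:main}, with $\eps_n$ replaced by $\sigma=\kappa\eps_n$. Choose a direction and a finite set $\mathcal F$ for which Lemma \ref{lam} gives the bound up to $\delta$. Put $M=s$ and $B=\lfloor p/(ks|\mathcal F|)\rfloor$.

Add to the controls an index $\mathsf i$, uniform on $\{1,\dots,M\}$, and independent uniform variables $\xi_1,\dots,\xi_B$. Let $F_\lambda(z,\xi_b)$ have conditional law $\pi^\lambda(z)$ given $z$. The dictionary consists of the coordinates of $1\{\mathsf i=i\}F_\lambda(z,\xi_b)$ for $i\le M$, $b\le B$ and $\lambda\in\mathcal F$.

Let $P_{\mathbf b}$ have $u=F_\lambda(z,\xi_{b_{\mathsf i}})$. This error is $s$-sparse and satisfies Condition FS, and $\E|u|^2\lesssim\sigma^2$. Two such errors coincide when $b_{\mathsf i}=b'_{\mathsf i}$, which has probability $N/M$. Otherwise they are independent given $z$. So (\ref{overlap}) holds, and Step 3 applies again.
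\end{proof}

\section{Treatment Effects}

\subsection{Heterogeneous Effects and Other Saturated Models}
Suppose that $w$ takes finitely many values, that there is no common parameter, and that $u$ parametrizes all nearby conditional laws, with bounded inverse Jacobian. Let $q=\infty$ and $\sqrt n\eps_{nl}\to\infty$ for all $l$. The first-order conditions in (\ref{imm}) then determine $\phi$ uniquely: it is the usual efficient moment.

By Theorem \ref{t:main}, root-$n$ estimation is possible if and only if every monomial $\eps_n^\gamma$ that occurs in the Taylor expansion of $b_\phi$ is $O(n^{-1/2})$. The usual remainder calculation is therefore sharp for every smooth functional of such a model. This includes nonlinear functionals, and mediation and multi-period effects with discrete later-stage variables.

For example, take the average treatment effect with a binary outcome, outcome regressions $g_0,g_1$ and propensity score $m$. The moment of Hahn (1998), which BCH use, has
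$$b_\phi=u_m\{u_{g_1}/m^\circ+u_{g_0}/(1-m^\circ)\}.$$
We recover the necessity of the product condition, proved by Jin and Syrgkanis (2024). Moreover $V_2=\infty$. By Theorem \ref{t:sparse}, the growth condition of BCH cannot be relaxed to $s\log p\gg\sqrt n$ for this parameter when $p\ge s^{2+a}$.

\subsection{The Partially Linear Model with an Unknown Error Law}
We return to (\ref{plm}). No preliminary estimate of $\alpha_0$ is needed here.

\medskip
\noindent\textbf{Condition PL.} \textit{(i) $\E[\zeta\mid z,d]=0$, $\E[\zeta^2\mid z,d]=\sigma^2$, and $\E|\zeta|^3$ is bounded. (ii) The error $v$ is independent of $z$. It has a fixed, unknown, non-normal density $f$ with mean zero and finite variance. (iii) The first step $(g^\circ,m^\circ)$ has bounded $\E\,m^\circ(z)^2$. For a given integer $r\ge0$,
$$\|g-g^\circ\|_{r+2}\le\eps_g\to0,\qquad\|m-m^\circ\|_{r+2}\le\eps_m\to0,\qquad\sqrt n\,\eps_g\eps_m^{r+1}\to0 .$$}

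Let $\omega_1,\omega_2,\dots$ be distinct and dense in $(0,\infty)$. Let $B(v)$ be the vector of functions $1,\cos\omega_jv,\sin\omega_jv$ for $j\le J$. Put $\tilde v_i=d_i-m^\circ(z_i)$. Choose the instrument $\hat\psi=\hat c'B$ to minimize $\En\hat\psi(\tilde v)^2$ subject to
\begin{equation}\label{prog}
\En[\tilde v\,\hat\psi(\tilde v)]=1,\qquad\En[\hat\psi^{(j)}(\tilde v)]=0\quad(j=0,\dots,r),
\end{equation}
and set
$$\check\alpha=\frac{\En[\hat\psi(\tilde v)\{y-g^\circ(z)\}]}{\En[\hat\psi(\tilde v)d]}.$$
Let $\psi_J$ solve the same program with $\tilde v$ replaced by $v$ and $\En$ by $\E$. Imposing the restrictions on the residual $\tilde v$ follows the use of residual cumulants by Jin, Mackey and Syrgkanis (2025).

For smooth $f$, put $H_j=(-1)^jf^{(j)}/f$ and
$$I_r=\min_{a_0,\dots,a_r}\E\Big\{v-\sum_{j\le r}a_jH_j(v)\Big\}^2 .$$
In particular, $I_0=\Var(v)$ and $I_1=\Var(v)-1/\mathcal I(f)$.

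\begin{theorem}[\textbf{Efficient Inference in the Partially Linear Model}]\label{t:plm}
(1) For every sufficiently large fixed $J$, along every sequence satisfying Condition PL,
$$\sqrt n(\check\alpha-\alpha_0)\rightsquigarrow N\big(0,\ \sigma^2\E\psi_J(v)^2\big).$$
(2) Suppose also that $v$ is the sum of a bounded variable and an independent non-degenerate normal variable. Then $I_r>0$, and $\E\psi_J(v)^2\to1/I_r$ as $J\to\infty$.

(3) In the setting of claim (2), let $m^\circ$ be bounded, $\max(\eps_g,\eps_m)\le n^{-a}$, and $\sqrt n\,\eps_g\eps_m^r\to\infty$. Then (\ref{bound}) holds with $V=\sigma^2/I_r$, even if $f$ is known and $\zeta$ is known to be normal.
\end{theorem}

Suppose that the first step has error of order $\sqrt{s\log p/n}$ in every $L^q$ norm, as the Lasso does with well-conditioned sub-Gaussian controls and light-tailed errors. Then claim (1) gives root-$n$ inference for $s\log p=n^b$ with any $b<1$, using $r=\lfloor b/(1-b)\rfloor$. In the setting of claims (2) and (3), as $b$ crosses $1/2$ the efficient variance jumps from
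$$\frac{\sigma^2}{\Var(v)}\qquad\text{to}\qquad\frac{\sigma^2}{\Var(v)-1/\mathcal I(f)} .$$
For $1/2<b<2/3$, Theorem \ref{t:sparse} shows that the second value is also the exact bound under sparsity.

\begin{proof}
Step 1. (The restrictions are linearly independent.) Suppose that the population restrictions are linearly dependent for every $J$. The spaces of dependencies are nested, so one non-zero vector $(a_0,\dots,a_r,a_*)$ works for all $J$. By continuity, the characteristic function $\varphi$ of $v$ satisfies
$$\sum_{j\le r}a_j(\mathrm i\omega)^j\varphi(\omega)=\mathrm i\,a_*\varphi'(\omega)\qquad\text{for all real }\omega .$$
If $a_*=0$, then every $a_j$ is zero, because $\varphi\ne0$ near the origin. Otherwise $\varphi$ is the exponential of a polynomial. By the theorem of Marcinkiewicz (1939), such a characteristic function belongs to a normal or degenerate law, which is a contradiction.

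The restrictions thus have full rank for large $J$. The matrix $\E B(v)B(v)'$ is non-singular because $v$ has a density. The sample moments in the program converge to their population values. Hence $\hat c\to_Pc$, where $\psi_J=c'B$.

Step 2. (Bias.) Put $u_g=g-g^\circ$ and $u_m=m-m^\circ$, so that $\tilde v=v+u_m$. Define $\hat H(u)=\hat c'\E B(v+u)$. Its derivatives are $O_P(1)$, uniformly in $u$. Expectations below hold $\hat c$ fixed.

By (\ref{prog}) and the independence of $v$ and $z$, we have $\E\hat H^{(j)}(u_m)=O_P(n^{-1/2})$ for $j\le r$. Taylor's formula gives
$$\hat H^{(j)}(0)+\sum_{i=1}^{r-j}\hat H^{(j+i)}(0)\frac{\E u_m^i}{i!}=O_P(\eps_m^{r+1-j}+n^{-1/2}).$$
Downward induction from $j=r$ yields $\hat H^{(j)}(0)=O_P(\eps_m^{r+1-j}+n^{-1/2})$. A further Taylor expansion and H\"older's inequality give
$$\E[\hat H(u_m)u_g]=O_P(\eps_g\eps_m^{r+1}+\eps_gn^{-1/2})=o_P(n^{-1/2}).$$
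Since $(\En-\E)[B(\tilde v)u_g]=O_P(\eps_gn^{-1/2})$, it follows that $\En[\hat\psi(\tilde v)u_g]=o_P(n^{-1/2})$.

Step 3. (Claim (1).) The denominator of $\check\alpha$ equals $1+\En[\hat\psi(\tilde v)m^\circ(z)]$. It tends to one in probability, because $\E\psi_J(v)=0$ and $v$ is independent of $z$. The terms $\{B(\tilde v)-B(v)\}\zeta$ have mean zero and variance $O(\eps_m^2)$. Together with Step 2, this gives
$$\sqrt n(\check\alpha-\alpha_0)=\sqrt n\,\En[\psi_J(v)\zeta]+o_P(1).$$
Lyapunov's theorem proves the claim.

Step 4. (Claim (2).) Under the added assumption, $f(v-u)/f(v)$, its reciprocal, and each of its derivatives in $u$ are bounded by $Ce^{C|v|}$ for bounded $u$. In particular $H_j\in L^2(f)$, and integration by parts gives $\E\psi^{(j)}(v)=\E[\psi(v)H_j(v)]$.

By Step 1, the functions $H_0,\dots,H_r,v$ are linearly independent, so $I_r>0$. The value $\E\psi_J(v)^2$ is the last diagonal entry of the inverse Gram matrix of their projections on the span of $B$. The trigonometric functions are dense in $L^2(f)$, so this entry tends to $1/I_r$.

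Step 5. (Claim (3).) Consider the submodel with $\zeta\sim N(0,\sigma^2)$ independent of $(z,v)$, and with $q=\infty$. It has
$$L(t,u)=\exp\Big\{\frac{(td+u_g)\zeta}{\sigma^2}-\frac{(td+u_g)^2}{2\sigma^2}\Big\}\frac{f(v-u_m)}{f(v)} .$$
Condition SM holds on a small ball of values of $t$, by Step 4 and because $d$ is sub-Gaussian. Pass to subsequences so that Condition FS holds.

We have $\partial_tL=d\zeta/\sigma^2$. The derivative of order $(i,j)$ in $(u_g,u_m)$ is $H_j(v)$ times a Hermite polynomial of degree $i$ in $\zeta/\sigma$, up to a constant. Only the terms with $i=1$ are correlated with $\partial_tL$, and $(1,j)\in\Gamma$ exactly when $j\le r$. The matrix $G$ does not depend on $z$. So (\ref{formula}) gives $I=I_r/\sigma^2$ and $V=\sigma^2/I_r$, and Theorem \ref{t:main}(1) applies.
\end{proof}

\section{Deferred Proofs: Proof of Lemma \ref{lam}}\label{s:def}

Put $R_{n,\lambda}=\sqrt n(\bar L_{n,\lambda}-\bar L_{n,0})$ and $g_{n,\lambda}=R_{n,\lambda}/\bar L_{n,0}$. Under $Q_{n,0}$, the variable $g_{n,\lambda}$ has mean zero. Its second moment is $\E_0[R_{n,\lambda}^2/\bar L_{n,0}]$. The integrand converges in probability to $\lambda^2S^2$ and is bounded in $L^{4/3}(\mathrm P_0)$. The second moment therefore tends to $\lambda^2\|S\|_2^2$. In the same way, $g_{n,\lambda}-\lambda g_{n,1}\to0$ in $L^2(Q_{n,0})$.

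By H\"older's inequality,
$$\E_{Q_{n,0}}|g_{n,\lambda}|^{5/2}\le\|R_{n,\lambda}\|_4^{5/2}\,\|1/\bar L_{n,0}\|_4^{3/2}=O(1).$$
Hence $\max_{i\le n}|g_{n,\lambda}(z_i,w_i)|=o_P(\sqrt n)$ and $\En g_{n,\lambda}^2\to_P\lambda^2\|S\|_2^2$. Also, $Z_n=\sqrt n\,\En g_{n,1}\rightsquigarrow N(0,\|S\|_2^2)$. Expanding the logarithm gives, under $Q_{n,0}$,
$$\log\frac{dQ_{n,\lambda}^{\otimes n}}{dQ_{n,0}^{\otimes n}}=\sum_{i=1}^n\log\Big(1+\frac{g_{n,\lambda}(z_i,w_i)}{\sqrt n}\Big)=\lambda Z_n-\frac{\lambda^2}{2}\|S\|_2^2+o_P(1).$$
The experiments thus converge to the observation of a single $N(\lambda,\|S\|_2^{-2})$ variable, with target $\lambda\dot\alpha$.

We now use the H\'ajek--Le Cam asymptotic minimax theorem (Le Cam, 1972; see also van der Vaart and Wellner, 1996, Section 3.11). It states that the limiting minimax risk over a finite set of $\lambda$ is at least the corresponding risk in the limit experiment. For bowl-shaped loss, the supremum of the latter over finite sets is $\E\,\ell(Z\dot\alpha/\|S\|_2)$. The $o(1)$ error in the target is negligible because $\ell$ is Lipschitz. \qed

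\end{document}
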